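\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{ques}[theo]{Question}
\newtheorem{algo}[theo]{Algorithm}
\numberwithin{equation}{section}
\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\phi}{\varphi}

\title{Vizing's theorem in polylogarithmic distributed time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a deterministic algorithm in the \LOCAL{} model that properly colors the edges of any $n$-vertex simple graph of maximum degree $\Delta$ with $\Delta+1$ colors in $\poly(\log n)$ rounds. The running time does not depend on $\Delta$. Previous distributed algorithms for Vizing's theorem take $\poly(\Delta,\log n)$ rounds, and a polynomial dependence on $\Delta$ is unavoidable for algorithms that work by augmenting an arbitrary partial coloring. Our two main tools are a local procedure for sampling matchings that are very close to perfect, and a precoloring extension theorem for graphs with small boundary.
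\end{abstract}

\maketitle

\section{Introduction}

A \emph{proper $q$-edge-coloring} of a graph assigns one of $q$ colors to each edge so that edges with a common endpoint get different colors. Throughout, $G$ is a simple graph with $n$ vertices and maximum degree $\Delta$. At least $\Delta$ colors are needed, and one more always suffices:

\begin{theo}[Vizing \cite{Viz}]
Every simple graph of maximum degree $\Delta$ has a proper $(\Delta+1)$-edge-coloring.
\end{theo}

We study this theorem in Linial's \LOCAL{} model \cite{Lin}. The vertices of $G$ are processors. They have distinct $O(\log n)$-bit identifiers and know $n$ and $\Delta$. In each round they exchange arbitrary messages with their neighbors, and in the end each of them outputs the colors of its edges. An algorithm is considered \emph{efficient} if it takes $\poly(\log n)$ rounds.

Fischer, Ghaffari, and Kuhn \cite{FGK} found an efficient deterministic algorithm that uses $2\Delta-1$ colors, and asked how close to Vizing's bound one can get in polylogarithmic time. Subsequent work has gone in two directions. The first keeps the running time polylogarithmic and spends extra colors. Ghaffari, Kuhn, Maus, and Uitto \cite{GKMU} use $(1+\eps)\Delta$ colors when $\Delta$ is large, and Chang, He, Li, Pettie, and Uitto \cite{CHLPU} use $\Delta+\sqrt{\Delta}\,\poly(\log\Delta)$. The second direction saves colors and spends time polynomial in $\Delta$. Su and Vu \cite{SV} reached $\Delta+2$ colors in this way, and Bernshteyn reached Vizing's bound:

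\begin{theo}[Bernshteyn \cite{Ber}]\label{theo:Ber}
A proper $(\Delta+1)$-edge-coloring can be found by a deterministic \LOCAL{} algorithm in $\poly(\Delta,\log n)$ rounds.
\end{theo}

The dependence on $n$ was improved by Christiansen \cite{Chr} and by Bernshteyn and Dhawan \cite{BD}, whose algorithms take $\tilde O(\Delta^{84}\log^5n)$ deterministic and $O(\Delta^{36}\log^2n)$ randomized rounds. For bipartite graphs, Bourreau, Brandt, and Narayanan \cite{BBN} recently obtained $O(f(\Delta)\log n)$ rounds with a superpolynomial function $f$. This leaves the following question.

\begin{quote}
\textsl{Can a proper $(\Delta+1)$-edge-coloring be found efficiently when $\Delta$ is unbounded?}
\end{quote}

There is a concrete obstacle. The algorithms of \cite{Ber,Chr,BD} repeatedly extend a partial coloring by recoloring a small subgraph, and there are partial colorings for which every such subgraph has diameter $\Omega(\Delta\log(n/\Delta))$ \cite{CHLPU}. Bernshteyn and Dhawan expressed doubt that their approach could give even a linear dependence on $\Delta$. We remove the dependence altogether.

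\begin{theo}[Main theorem]\label{theo:main}
There are an absolute constant $C$ and a deterministic \LOCAL{} algorithm that finds a proper $(\Delta+1)$-edge-coloring of any $n$-vertex simple graph of maximum degree $\Delta$ in $O(\log^Cn)$ rounds.
\end{theo}

This answers the question of \cite{FGK}. The number of colors is optimal, and $\Omega(\log n)$ rounds are necessary already for constant $\Delta$ \cite{CHLPU}. To our knowledge the theorem is new even for bipartite graphs. One ingredient is purely combinatorial.

\begin{theo}[Forbidden colors]\label{theo:pre}
Let $T$ be a simple graph, and let each vertex $v$ have a set $F(v)\subseteq[\Delta+1]$ of forbidden colors, with $\deg(v)+|F(v)|\le\Delta$. Suppose that $\sum_v|F(v)|\le\Delta-5-\log_2\Delta$ and that every color is forbidden at no more than two vertices. Then $T$ has a proper $(\Delta+1)$-edge-coloring in which no vertex is incident to an edge of a color forbidden at it.
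\end{theo}

The case when every color is forbidden at most once is essentially Vizing's bound for the star multigraphs of Chetwynd and Hilton \cite{CH}.

Our constant $C$ is very large, and we do not try to optimize it.

\begin{ques}
Can a proper $(\Delta+1)$-edge-coloring be found in $\tilde O(\log^2n)$ rounds for every $\Delta$?
\end{ques}

We outline the proof in \S\ref{sec:overview} and collect our tools in \S\ref{sec:prelim}. In \S\ref{sec:dense} we prove Theorem~\ref{theo:pre} and use it to simplify $G$. Section~\ref{sec:match} contains the matching procedure, and \S\ref{sec:color} uses it to assign all but $\poly(\log n)$ of the colors. The proof of Theorem~\ref{theo:main} is completed in \S\ref{sec:end}.

\section{Informal Overview}\label{sec:overview}

\subsection{Removing perfect matchings}
Suppose that $G$ is regular and $\Delta$ is large. If we could remove $\Delta-k$ perfect matchings, with $k=\poly(\log n)$, then Theorem~\ref{theo:Ber} would finish the job. Perfect matchings need not exist, so we allow ourselves to \emph{cut} an edge into two half-edges, which may be matched separately. A cut edge is colored at the very end, and its endpoints lose their spare color. We ensure that no vertex loses it twice, and that the set $Z$ of vertices that have lost it is sparse and random-like. Keeping such a set sparse while removing one matching at a time is also the strategy of \cite{BBN}. Here we must remove $\Delta/\poly(\log n)$ matchings at once, and on average a matching may only cause cuts at a $o(1/\Delta)$ fraction of the vertices.

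\subsection{Small dense sets}
This accuracy is impossible if $G$ contains a set of roughly $\Delta$ vertices that has odd size and few outgoing edges, such as an odd clique. We replace each such set by \emph{two} vertices that share its outgoing edges. Every color then appears at most twice on the boundary of the set, so Theorem~\ref{theo:pre} colors its interior afterwards.

\subsection{Local matchings}
Cutting the graph into pieces of small diameter loses a $1/\poly(\log n)$ fraction of a matching, which is far too much. Instead we grow a matching region by region. Near the border of the current region we interpolate slowly between the matching and a fixed fractional perfect matching. The interpolation creates small errors at the vertices, and these can be corrected locally provided that $O(\log n)$ linear equations per group of vertices hold approximately. We enforce the equations by merging matchings along alternating paths, at the cost of $\poly(\log n)$ unmatched vertices per group. The merging step is inspired by work on budgeted matchings \cite{GRSZ} and by the Beck--Fiala argument \cite{BF}.

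\subsection{The last colors}
What remains has polylogarithmic degree, but the vertices of $Z$ have no spare color. Since $Z$ does not percolate, every long alternating path passes through many places where Vizing's fan argument works. We can therefore finish with the multi-step Vizing chains of Greb\'ik--Pikhurko \cite{GP} and Bernshteyn \cite{Ber}.

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Parameters}
We assume that $n$ is large and let $L=\lceil\log_2n\rceil$. We write $a\lll b$ if $b=a^c$ for a sufficiently large absolute constant $c\in\mathbb N$. Fix, from left to right,
\[
L\lll D_0\lll k_0\lll1/\delta\lll D_1\lll1/\pi\lll r_1\lll1/\eps .
\]
All these numbers are $\poly(\log n)$. By Theorem~\ref{theo:Ber} we may assume that $\Delta\ge1/\eps$. A quantity is \emph{moderate} if it is at most $r_1^{O(1)}$, with an exponent that does not depend on the choice of $\eps$. ``With high probability'' (w.h.p.) means with probability at least $1-n^{-c}$ for any prescribed constant $c$.

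\subsection{Distributed tools}
We use the following known facts, in which $\rho=\poly(\log n)$. Diameters are measured in the whole graph.
\begin{itemize}
\item One can efficiently and deterministically find a \emph{network decomposition with separation $\rho$} \cite{RG}. This is a partition of the vertices into clusters of diameter $\rho L^{O(1)}$, arranged in $O(L)$ classes, such that clusters of the same class are more than $\rho$ apart.
\item A procedure that handles vertices or edges one at a time in an arbitrary order, reading and writing only within distance $\rho$, can be implemented efficiently \cite{GKM,RG}.
\item One can efficiently sample a partition into parts of diameter $\poly(\log n)$ that splits any given ball of radius $\rho$ with probability at most $\pi$ \cite{MPX}.
\item A locally checkable problem that has an efficient algorithm succeeding w.h.p.\ has an efficient deterministic algorithm \cite{GHK,RG}.
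\end{itemize}
Objects shown to exist within a set of diameter $\poly(\log n)$ are found by exhaustive search.

\subsection{Half-edges, flows, and cuts}
We work with multigraphs that may have \emph{half-edges}, each attached to one vertex. A \emph{link} is an edge or a half-edge. We think of half-edges as leading to an extra point $\infty$, the \emph{ground}. A graph is \emph{$r$-regular} if each vertex has $r$ links, and a \emph{perfect matching} contains exactly one link at each vertex. For a vertex set $S$, let $e(S)$ be the number of edges inside $S$, and let $\partial S$ be the set of links with exactly one end in $S$.

A \emph{flow} is a real function $f$ on the links, and a \emph{demand} is a real function on the vertices. We put $\dv f(v)=\sum_{e\ni v}f(e)$. A demand at $v$ can be realized along any path from $v$ to the ground, using alternating signs. By Edmonds' theorem \cite{Edm}, the convex hull of the perfect matchings is
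\[
\mathcal P=\{z\ge0:\ \dv z=1,\ \ z(\partial S)\ge1\text{ whenever }|S|\text{ is odd}\}.
\]

The next lemma is a variant of the cut-counting theorems of Karger \cite{Kar} and Fung, Hariharan, Harvey, and Panigrahi \cite{FHHP}.

\begin{lemma}\label{lem:count}
In an undirected capacitated network, let $U$ be a set of vertices, each having connectivity at least $\lambda$ to $\infty$. As $S\not\ni\infty$ ranges over the sets whose boundary has capacity at most $\alpha\lambda$, the trace $S\cap U$ takes at most $(|U|+1)^{4\alpha}$ values.
\end{lemma}
\begin{proof}
Suppose the traces shatter $A\subseteq U$. By the Lov\'asz--Cherkassky theorem (see \cite[Ch.~73]{Sch}), there is a fractional packing of paths between distinct points of $A\cup\{\infty\}$ in which the paths ending at each point have total weight equal to its connectivity to the others. The total weight is thus at least $\lambda|A|/2$. A random subset of $A$ separates the ends of each path with probability $1/2$, so $\lambda|A|/4\le\alpha\lambda$. Now apply the Sauer--Shelah lemma.
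\end{proof}

\subsection{Fans}\label{sub:fans}
Let $xy$ be an uncolored edge in a proper partial coloring, and let $M(v)$ be the set of colors missing at $v$. The \emph{fan} at $x$ starts with the edge $xy$ and the \emph{leaf} $y$. Whenever a color missing at a leaf $z$ appears on an edge $xz'$, we add this edge; if $z'$ is new, it becomes a leaf with \emph{parent} $z$. To \emph{shift to} a leaf $z$, follow the chain of parents from $y$ to $z$, give each edge the color of the next, and uncolor the last edge $xz$. If the fan cannot grow and the missing sets of $x$ and of the leaves are pairwise disjoint, then
\begin{equation}\label{eq:fan}
\text{number of fan edges}\ =\ 1+\sum_{\text{leaves }z}|M(z)|.
\end{equation}

\begin{lemma}[Vizing]\label{lem:fan}
Stop growing the fan as soon as these missing sets fail to be disjoint. Then either a shift allows us to color the uncolored edge, or the newest leaf $z'$ and an older leaf $z$ miss a common color $\sigma\notin M(x)$. In the latter case, for each $\gamma\in M(x)$, one of $z,z'$ has the following property: the maximal $\gamma\sigma$-path starting there avoids $x$ and is not changed by shifting to that leaf.
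\end{lemma}
\begin{proof}
If a leaf misses a color of $M(x)$, shift to it. Otherwise the chain to $z$ uses neither $\gamma$ nor $\sigma$, so $z$ works unless its path ends at $x$. In that case the path from $z'$ avoids both $x$ and $z$, and shifting to $z'$ can only move $\sigma$ to an edge $xz$.
\end{proof}

After the shift, swapping the colors on this path allows us to use $\gamma$ on the uncolored edge.

\section{Removing Small Dense Sets}\label{sec:dense}

\subsection{Proof of Theorem \ref{theo:pre}}
In this subsection a color is \emph{missing} at $v$ if it is neither used nor forbidden there. A color is \emph{clean} if it is forbidden nowhere, and \emph{double} if it is forbidden twice. Let $b=\sum_v|F(v)|$.

\begin{lemma}\label{lem:step}
Let $py$ be uncolored and let $\alpha$ be missing at $p$. For $\beta\ne\alpha$, let $m(\beta)$ count the pairs $(v,c)$ with $v\ne p$ and $c\in F(v)\cap\{\alpha,\beta\}$. Suppose $m(\beta)\le2$ for all $\beta$, and $m(\beta)\le1$ for $\beta\in F(p)$. Let $j$ be the number of $\beta\in F(p)$ with $m(\beta)=1$. If $y$ misses more than $j$ colors, then the coloring can be extended to $py$ by swapping the colors on at most one $\alpha\beta$-path and recoloring edges at $p$.
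\end{lemma}
\begin{proof}
Grow the fan at $p$ until one of the following happens: a leaf misses a color missing at $p$; a leaf misses some $\beta\in F(p)$ with $m(\beta)=0$; or two leaves miss the same color $\beta$. This must happen. Otherwise, with $s$ leaves at the end, the leaves miss at least $j+s$ distinct colors, of which $s-1$ are on fan edges and at most $j$ are in $F(p)$.

In the first case we shift. Otherwise, call a maximal $\alpha\beta$-path from $p$ or from a leaf \emph{blocked} if $\alpha$ or $\beta$ is forbidden at its last vertex. An unblocked path can be swapped. If $\beta\in F(p)$, then no such path from a leaf reaches $p$, and more than $m(\beta)$ leaves miss $\beta$. Swap an unblocked path from one of them, shift to that leaf, and use $\alpha$.

Now let $\beta\notin F(p)$ be missing at the newest leaf $z'$ and at an older leaf $z$. Let $P,Q,Q'$ be the paths from $p,z,z'$. If $P=Q$, swap it, shift to $z'$, and use $\beta$. If $P\ne Q$ and one of them is unblocked, swap that one, shift to $z$, and use $\beta$ or $\alpha$, respectively. If both are blocked, then $Q'$ is disjoint from them and unblocked, since $m(\beta)\le2$. Swap $Q'$, shift to $z'$, and use $\alpha$.
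\end{proof}

\begin{lemma}\label{lem:double}
Suppose $py$ is the only uncolored edge and a clean color $\alpha$ is missing at $p$. If $F(p)$ contains $j<2^{h+1}$ double colors and $b\le\Delta-5-h$, then all of $T$ can be colored.
\end{lemma}
\begin{proof}
We use induction on $h\ge0$. Since $y$ misses at least two colors, Lemma~\ref{lem:step} settles the case $j\le1$. Let $j\ge2$, and let $c_0$ and $c_2$ be the numbers of clean and double colors. Then $c_0-c_2=\Delta+1-b\ge6$. As $j\le c_2$, the number of vertices at which more than $j/2$ double colors are forbidden is at most $\min\{c_2,4c_2/j\}\le c_2+4-j$. Hence there are $j+1$ clean colors $\alpha_i\ne\alpha$, each of which is either missing at $y$ or used on an edge $yy_i$ such that $F(y_i)$ contains at most $j/2$ double colors.

Temporarily delete these edges $yy_i$ and forbid $\alpha_i$ at $y_i$. Now Lemma~\ref{lem:step} colors $py$. At most two of the $\alpha_i$ stop being missing at $y$: one through the swap and one on the edge $py$. Lift the temporary prohibitions and restore all the other edges. At most two edges remain, say $yy_1$ and $yy_2$, and $\alpha_i$ is clean and missing at $y_i$. Apply the inductive hypothesis to $y_1y$ in $T-yy_2$, with $\alpha_2$ forbidden at $y_2$. Then apply it to $y_2y$ in $T$.
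\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:pre}]
Suppose first that there are no double colors, and let $W=\{v:|F(v)|\ge2\}$. Color the edges $py$ inside $W$ first. Lemma~\ref{lem:step} applies with any $\alpha$ missing at $p$, because $y$ misses at least $\Delta+1-(|W|-2)-|F(y)|>|F(p)|$ colors. Then color the other edges, choosing $p\notin W$, so that $j\le1$.

Now use induction on the number of double colors. Replace a double color $\gamma\in F(p)$ by a clean color $\alpha$ in the set $F(p)$, and color the resulting instance. If $p$ has an edge of color $\gamma$, uncolor it and apply Lemma~\ref{lem:double} to the original instance with $h=\lfloor\log_2\Delta\rfloor$.
\end{proof}

\subsection{The reduced graph}
We write $d(w)$ for the number of edges at $w$, not counting half-edges, and $\mu(x,w)$ for the number of edges between $x$ and $w$.

\begin{prop}\label{prop:reduce}
Finding a proper $(\Delta+1)$-edge-coloring of $G$ reduces efficiently to finding one for the edges of a $\Delta$-regular multigraph $H$ with half-edges and at most $n$ vertices. Each vertex of $H$ is either \emph{ordinary} or a \emph{terminal}, and some terminals are called \emph{pairs}. Two ordinary vertices are joined by at most one edge, and two vertices that are ordinary or pairs are joined by at most four. Moreover:
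\begin{enumerate}
\item[(H1)] For every terminal $w$ we have $d(w)\le2\Delta/3$, and $d(w)\le0.63\Delta$ unless $w$ is a pair. Also $d(w)+\mu(x,w)\le0.97\Delta$ for every ordinary $x$.
\item[(H2)] $|\partial S|\ge\Delta-\delta|S|$ for every nonempty $S$.
\item[(H3)] $|\partial S|\ge1.03\Delta$ if $|S|$ is odd and $3\le|S|\le\Delta/100$.
\end{enumerate}
\end{prop}
\begin{proof}
For nonempty $T\subseteq V(G)$, let $\Phi(T)=2e(T)-\Delta(|T|-1)-\delta|T|$. Call $T$ \emph{solid} if $\Phi(T)>\sum\Phi(T_i)$ for every family of disjoint nonempty proper subsets $T_i$ of $T$, including the empty family. Let $\mathcal T$ be a family of disjoint sets maximizing $\sum\Phi(T)$. By refining it, we may assume that its members are solid.

If a solid set $X$ meets exactly the members $T_1,\dots,T_j$, supermodularity gives
\[
\Phi(X\cup T_1\cup\dots\cup T_j)+\sum\Phi(X\cap T_i)\ \ge\ \Phi(X)+\sum\Phi(T_i).
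\]
This contradicts the optimality of $\mathcal T$ unless $X$ lies in one member. So $\mathcal T$ consists of the maximal solid sets. A solid set $T$ is connected, and each of its vertices has more than $\Delta/2$ neighbors in $T$. Since $\Phi(T)>0$, we have $\Delta<|T|<\Delta/\delta$, and at most $(1-\delta)\Delta$ edges leave $T$. In particular $T$ has diameter $O(1/\delta)$, so $\mathcal T$ can be computed efficiently. By optimality, a vertex outside $\bigcup\mathcal T$ has at most $\Delta/2+1$ neighbors in any $T\in\mathcal T$.

The ordinary vertices are those outside $\bigcup\mathcal T$. For each $T\in\mathcal T$, delete the edges inside $T$, divide the vertices of $T$ that have outgoing edges into two parts, and contract each part to a terminal. A part with two vertices gives a pair. Finally, add half-edges to make the graph $\Delta$-regular. A round in $H$ takes $O(1/\delta)$ rounds in $G$, and a coloring of $H$ extends to each $G[T]$ by Theorem~\ref{theo:pre}.

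\emph{Choice of the parts, and} (H1). The \emph{weight} of a vertex of $T$ is its number of outgoing edges, which is at most $\Delta/2$. The greedy rule takes vertices in decreasing order of weight and adds each to the lighter part. Under this rule, the heavier part is a single vertex, or a pair carrying at most $2/3$ of the total weight, or carries at most $5/8$ of it.

Call a vertex \emph{light} if its weight is at most $\sqrt\Delta$. An ordinary vertex sends at most $\sqrt\Delta$ edges to the other vertices of $T$. So if the light vertices weigh less than $0.3\Delta$ in total, the greedy rule gives (H1). Otherwise, apply the greedy rule to the non-light vertices; both parts get weight at most $\Delta/2$. Put each light vertex in the heavier part with probability $\max\{1/4,\lambda\}$, where $\lambda\le1/2$ is the value that equalizes the expected weights. If $\lambda\ge1/4$, both parts have expected $d(w)$ at most $\Delta/2$ and expected $\mu(x,w)$ at most $(3/8+o(1))\Delta$. If $\lambda<1/4$, this remains true for the lighter part, and for the heavier part the bounds are $5\Delta/8$ and $(1/8+o(1))\Delta$. By Hoeffding's inequality, some outcome satisfies (H1).

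(H2). Let $S$ contain $i$ ordinary vertices and terminals from $T_1,\dots,T_j$. Let $X\subseteq V(G)$ be the union of these vertices and sets. The inequality $\Phi(X)\le\sum\Phi(T_l)$ gives $2e_H(S)\le\Delta(i+j-1)+\delta i$. Now use $|\partial S|=\Delta|S|-2e_H(S)$.

(H3). Let $S$ contain $i$ ordinary vertices and $j$ terminals. The half-edges at the terminals suffice if $j\ge4$, or if $j=3$ and some terminal is not a pair. If all terminals in $S$ are pairs, then $2e(S)\le4|S|^2$, so $|\partial S|\ge0.96\Delta|S|$. In general $|\partial S|\ge(0.99i-j/3)\Delta$, which handles $j\le2$, $i\ge2$. Finally, if $S=\{x,w,w'\}$ with only $x$ ordinary, then $2e(S)\le d(w)+\mu(x,w)+d(w')+\mu(x,w')\le1.94\Delta$.
\end{proof}

\section{The Matching Procedure}\label{sec:match}

In this section $H_r$ is an $r$-regular multigraph with half-edges, where $k_0\le r\le\Delta$. All distances are measured in $H_r$. We call $r$ \emph{early} if $r\ge r_1$ and \emph{late} otherwise, and accordingly set $D=D_1$ or $D=D_0$. Let $\eta=D^{-1/10}$ and $p=D/r$.

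A \emph{gauge} is a function $u\colon V\to[n^{-10},1]$ whose values at adjacent vertices differ by a factor of at most $e^\eps$. We fix one end of each link, and extend functions on vertices to links by evaluating at that end. We are given disjoint vertex sets of moderate diameter, called \emph{groups}, and a sign $s(v)=\pm1$ for each vertex in a group. The other vertices are \emph{free}. A demand $b$ is \emph{$u$-balanced} if $|b|\le u$ and $|\sum_{v\in C}s(v)b(v)|\le\max_Cu$ for every group $C$. We assume:
\begin{enumerate}
\item[(M1)] $|\partial S|\ge r/2$ for all nonempty $S$, and $|\partial S|\ge(1+\delta+4\eta)r$ if $|S|\ge3$ is odd.
\item[(M2)] Every vertex has at least $r/\sqrt D$ link-disjoint paths to the ground that stay within a moderate distance of it.
\item[(M3)] For a moderate $A$ and every gauge $u$, every $u$-balanced demand equals $\dv g$ for an efficiently computable flow $g$ with $|g|\le Au/r$.
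\end{enumerate}
Given a matching, call a vertex \emph{exposed} if it is within distance $L^2$ of an unmatched vertex.

\begin{prop}\label{prop:match}
Let $K$ contain each link of $H_r$ independently with probability $p$. W.h.p., $K$ is such that one can efficiently sample a matching $M\subseteq K$ with the following properties.
\begin{enumerate}
\item[(i)] $\P[e\in M]=(1\pm2\eta)/D$ for each $e\in K$.
\item[(ii)] Each vertex is exposed with probability at most $\pi$.
\item[(iii)] Every free vertex is matched, and each group has at most $L^6$ unmatched vertices.
\end{enumerate}
\end{prop}

\subsection{Sampling}

\begin{lemma}\label{lem:K}
W.h.p.\ the following hold, and $x$ and $f$ below are efficiently computable.
\begin{enumerate}
\item[(K1)] There is a flow $x$ on $K$ with $\dv x=1$ and $x(e)=(1\pm\eta)/D$ for all $e\in K$.
\item[(K2)] If $|S|\ge3$ is odd, $K[S]$ is connected, and $v\in S$, then the links of $\partial S$ within a moderate distance of $v$ have $x$-weight at least $1+\delta$.
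\item[(K3)] For a moderate $A'$, every $u$-balanced demand equals $\dv f$ for a flow $f$ on $K$ with $|f|\le A'u$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the double cover with vertices $v^+,v^-$. An edge $vw$ lifts to $v^+w^-$ and $v^-w^+$, and a half-edge at $v$ lifts to $v^+\infty$ and $v^-\infty$. For a set $T$ of lifted vertices and a set $F$ of links, let $|T|_F$ be the number of lifts of links of $F$ that leave $T$. Lift a demand by $\hat b(v^\pm)=\pm b(v)$. By the max-flow min-cut theorem and averaging over the two lifts, $b$ is the divergence of a flow supported on $F$ and bounded by $a$ if and only if $|\hat b(T)|\le a|T|_F$ for all $T$.

Fix $F$, and let $b_F=\dv((p-1_K)1_F)$. Let $\rho$ be moderate and larger than the distance in (M2). Let $F_i$ consist of the links within distance $i\rho$ of $F$, and put $F^+=F_{4L}$. We claim that w.h.p., for all $T$,
\begin{equation}\label{eq:sample}
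p|T|_F\le2|T|_{K\cap F^+}\qquad\text{and}\qquad|\hat b_F(T)|\le\eta L^{-2}\,|T|_{K\cap F^+}.
\end{equation}
We may assume that $|T|_F>0$. Then $|T|_{F_{i+1}}\le2|T|_{F_i}$ for some $i\le3L$. Each lift of an end of a link in $F_i$ has connectivity at least $\lambda=r/\sqrt D$ to $\infty$ in the lift of $F_{i+1}$. Hence $|T|_{F_i}=\alpha\lambda$ with $\alpha\ge1/2$, and by Lemma~\ref{lem:count} the trace of $T$ on these lifts has $n^{O(\alpha)}$ possibilities. For each trace, Chernoff bounds give $|T|_{K\cap F_i}\ge p\alpha\lambda/2$ and $|\hat b_F(T)|\le\eta L^{-2}p\alpha\lambda/2$, except with probability $\exp(-\Omega(\alpha D^{0.3}/L^4))$. A union bound proves \eqref{eq:sample}.

Use a network decomposition of moderate separation to partition the links into sets $F$ of moderate diameter, so that each link lies in $O(L)$ of the sets $F^+$. By \eqref{eq:sample}, $b_F=\dv f_F$ for a flow $f_F$ on $K\cap F^+$ bounded by $\eta/L^2$. Then $x=(1_K+\sum f_F)/D$ satisfies (K1). For (K3), take $g$ from (M3) and use \eqref{eq:sample} to replace each $g1_F$ by a flow on $K\cap F^+$ with the same divergence. Here $u$ varies by a factor of at most $2$ on $F^+$.

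By (M1), Lemma~\ref{lem:count} and Chernoff bounds, w.h.p.\ $|K\cap\partial S|\ge(1-\eta)p|\partial S|$ for all $S$. Thus $x(\partial S)\ge1+\delta$ for odd $|S|\ge3$. Next, apply \eqref{eq:sample} with $F$ the ball of radius $\rho$ about any $v'\in S$, and $T$ both lifts of $S$. It shows that $K\cap\partial S$ has a link within a moderate distance $\rho'$ of $v'$. If $S$ lies within distance $20D\rho'$ of $v$, then (K2) follows from the bound on $x(\partial S)$. Otherwise, being connected, $S$ contains $4D$ vertices within that distance of $v$ that are pairwise at least $4\rho'$ apart. These give $4D$ distinct links, of total weight at least $2$.
\end{proof}

\subsection{Merging two matchings}
Fix $K$ as in Lemma~\ref{lem:K}. Add a \emph{dummy} half-edge with $x=0$ at each vertex; a vertex that uses its dummy is \emph{unmatched}. From now on $\mathcal P$ refers to $K$ together with the dummies. For a vertex set $B$, a \emph{$B$-matching} $M$ selects a link $M(v)$ at each $v\in B$, so that an edge inside $B$ is selected by both ends or by neither.

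A demand is \emph{$u$-tame} if it is the sum of a $u$-balanced demand and $\dv h$, where $h$ is a flow on $K$ with $|h|\le u$. Tame demands form a convex set, and (K3) applies to them with $A'+1$ in place of $A'$.

Suppose we are given gauges $u_1,\dots,u_J$, with $J=O(L)$, and numbers $a_i(v,e)$ with $|a_i(v,e)|\le u_i(v)$ for all $v\in B$ and $e\ni v$. Let $a_i(M)$ be the demand $v\mapsto a_i(v,M(v))$ on $B$.

\begin{lemma}\label{lem:merge}
Let $M,M'$ be $B$-matchings with no unmatched free vertices. There is a $B$-matching $M^*$ with no unmatched free vertices such that:
\begin{itemize}
\item $M^*(v)=M(v)$ whenever $M(v)=M'(v)$;
\item in each group, the number of vertices unmatched in $M^*$ exceeds the average of the numbers for $M$ and $M'$ by $O(L^3)$;
\item for each $i$, the demand $a_i(M^*)-\frac12(a_i(M)+a_i(M'))$ is $O(L^3)$ times a $u_i$-tame demand.
\end{itemize}
\end{lemma}
\begin{proof}
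The vertices with $M(v)\ne M'(v)$ form alternating paths and cycles inside $B$, which we call \emph{pieces}. Each piece has a coefficient $\lambda$, initially $1/2$, and we treat its vertices as following $M$ with weight $\lambda$ and $M'$ with weight $1-\lambda$. We will change coefficients and \emph{break} edges; the resulting pieces inherit the coefficient. Pieces with one vertex are set aside until the end. A piece is \emph{live} if it has at least two vertices and $0<\lambda<1$. A vertex is \emph{loose} if it is unmatched in exactly one of $M,M'$. A piece has at most two loose vertices.

We proceed in phases. Each phase has a set $\mathcal A$ of groups, initially all of them, such that every edge of a live piece has an end that is free or in a group of $\mathcal A$. At the start of the phase, give each vertex $v$ of a live piece an \emph{anchor}. This is $v$ itself if $v$ is free or in a group of $\mathcal A$, and otherwise a neighbor of that kind in its piece. Repeat the following two steps $L+2$ times.

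\emph{Step 1.} Change the coefficients of the live pieces while preserving two kinds of sums. The first is, for each $C\in\mathcal A$ and each $i$, the signed sum of the current values of $a_i$ over the vertices anchored in $C$. A vertex $v$ anchored at itself has sign $s(v)$, and a vertex anchored at a neighbor $v'$ has sign $-s(v')$. The second is, for each group with at least five loose vertices in live pieces, its fractional number of unmatched vertices. With $P$ live pieces there are at most $J|\mathcal A|+2P/5$ linear constraints. So we can move coefficients to $0$ or $1$ until $P\le2J|\mathcal A|$.

\emph{Step 2.} Call a group \emph{saturated} once $8J(L+2)$ edges touching it have been broken in this phase. Call an edge \emph{breakable} if both ends lie in unsaturated groups. In each live piece in turn, break the median breakable edge, if there is one. In a cycle, break any breakable edge.

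At the end of the phase no live piece has a breakable edge. At most $2J|\mathcal A|(L+2)$ edges were broken, so at most $|\mathcal A|/2$ groups are saturated. These form the set $\mathcal A$ of the next phase. After $O(L)$ phases $\mathcal A$ is empty, and Step 1 leaves no live piece. Each group is touched by $O(L^3)$ broken edges.

Now round the one-vertex pieces. In each group, preserving the $J$ signed sums and the number of unmatched vertices, we can make all but $J+1$ coefficients integral. Round the rest, and those of free vertices, arbitrarily. Every vertex now selects $M(v)$ or $M'(v)$. If a broken edge is selected by only one end, let that end take its dummy instead. This defines $M^*$, and the first two assertions follow.

For the third, let $c(v)$ be the change in the value of $a_i$ at $v$ during one phase, so $|c(v)|\le2u_i(v)$. If $v$ has anchor $v'\ne v$, write $c(v)1_v=\dv(c(v)1_{vv'})-c(v)1_{v'}$. Thus $c$ is the divergence of a flow of size $O(u_i)$, plus a demand of size $O(u_i)$ whose signed sum on every group is zero. The final rounding and the new dummies contribute $O(L^3)$ times a $u_i$-balanced demand.
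\end{proof}

\subsection{Proof of Proposition \ref{prop:match}}
Let $\rho=20L/\eps$. Take a network decomposition with separation $L^2\rho$ and classes $1,\dots,J$. Let $\Omega_j$ be the set of vertices within distance $(J-j)\rho$ of the classes $1,\dots,j$. Let $X_j$ be the set of vertices within the same distance of the classes $1,\dots,j-1$. Then $\Omega_J=V$, and $\Omega_j$ is the union of $X_j$ and of the neighborhoods of the clusters of class $j$. We call these neighborhoods \emph{blocks}. They are far apart and have diameter $\poly(\log n)$.

Also sample a low-diameter partition that splits any given ball of radius $2\rho$ with probability at most $\pi$. Let $X_{J+1}$ be the set of ends of edges between different parts. For $j\le J+1$ define the gauge
\[
u_j(v)=\min\{1,\ n^{-10}e^{\eps\operatorname{dist}(v,X_j)}\},\qquad\theta_j=1-u_j .
\]
Then $\theta_1=0$, and $\theta_j$ vanishes beyond distance $\rho/2$ from $X_j$. In particular it vanishes outside $\Omega_{j-1}$ and at the neighbors of vertices outside $\Omega_{j-1}$.

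Starting from $m_0=x$, we construct vectors
\[
z_j=\theta_jm_{j-1}+u_jx+f_j\in\mathcal P\quad(j\le J+1),\qquad m_j=z_j+y_j\quad(j\le J).
\]
Here $f_j$ is a flow on $K$, the vector $m_j$ is an $\Omega_j$-matching on the links touching $\Omega_j$, and $y_j$ vanishes on the other links. Hence $\dv y_j=0$ on $\Omega_j$.

For a function $\omega$ on the vertices, let $\nabla_\omega y(v)=\sum_{e\ni v}(\omega(e)-\omega(v))y(e)$, so that $\nabla_\omega y=\dv(\omega y)-\omega\dv y$. For $j<i$ put $\omega_{ji}=u_i\prod_{j<h<i}\theta_h$. When constructing $m_j$ we will also find, for each $i>j$, a flow $g_{ji}$ on $K$ with
\begin{equation}\label{eq:g}
\dv g_{ji}=\nabla_{\omega_{ji}}y_j,\qquad|g_{ji}|\le A''\eps u_i,
\end{equation}
where $A''$ is moderate.

\emph{The correction $f_i$.} Set $f_i=\sum_{j<i}(g_{ji}+\omega_{ji}f_j)$. Unrolling the recursion gives
\[
u_i(z_{i-1}-x)=\sum_{j<i}\omega_{ji}f_j+\sum_{j<i-1}\omega_{ji}y_j .
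\]
For $j<i-1$ we have $\dv(\omega_{ji}y_j)=\nabla_{\omega_{ji}}y_j$, because $\omega_{ji}$ has the factor $\theta_{j+1}$, which vanishes outside $\Omega_j$. As $\dv(z_{i-1}-x)=0$, it follows that
\[
\dv f_i=\nabla_{u_i}(m_{i-1}-x)=-\dv\big(\theta_i(m_{i-1}-x)\big).
\]
The last equality holds since $\dv m_{i-1}=1$ wherever $\theta_i\ne0$. Therefore $\dv z_i=1$.

To bound $f_i$, let $\psi_0=0$ and $\psi_i=\theta_i\psi_{i-1}+|f_i|$. Then $|f_i|\le u_i(JA''\eps+\psi_{i-1})$, so $\psi_i\le\psi_{i-1}+JA''\eps$. Hence $|f_i|\le J(J+1)A''\eps u_i\le\pi u_ix$ on $K$, and
\begin{equation}\label{eq:z}
z_i\ge\theta_im_{i-1}+(1-\pi)u_ix\ge0 .
\end{equation}

\emph{The odd-set constraints.} It is enough to check odd sets $S$ with $|S|\ge3$ and $K[S]$ connected. If $S\subseteq\Omega_{i-1}$, then by parity $m_{i-1}$ uses a link $e\in\partial S$. The gauge $u_i$ is at least $(1-\pi)u_i(e)$ within a moderate distance of $e$. So (K2) and \eqref{eq:z} give
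\[
z_i(\partial S)\ge1-u_i(e)+(1-\pi)^2(1+\delta)u_i(e)\ge1 .
\]
Otherwise $S$ has a vertex at which $u_i=1$, and (K2) at that vertex gives $z_i(\partial S)\ge(1-\pi)^2(1+\delta)\ge1$. Thus $z_i\in\mathcal P$.

\emph{The matching $m_j$.} On $X_j$ we keep $m_{j-1}$. Let $B$ be a block. By Edmonds' theorem, with the edges leaving $B$ treated as half-edges, $z_j$ restricts to a convex combination of $B$-matchings. By \eqref{eq:z}, those that disagree with $m_{j-1}$ on a link touching $X_j$ have total weight $O(n^{-9})$. Discard them and round the remaining coefficients. We obtain $N=2^{O(L)}$ $B$-matchings, with $N$ a power of two, whose average is within $n^{-7}$ of $z_j$ on every link touching $B$. Their unmatched vertices were all unmatched in $m_{j-1}$.

Merge these matchings along a complete binary tree, using Lemma~\ref{lem:merge} with
\[
a_i(v,e)=\frac{\omega_{ji}(e)-\omega_{ji}(v)}{4J\eps}\qquad(j<i\le J+1).
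\]
The results for the different blocks are consistent with $m_{j-1}$ on $X_j$, and together they define $m_j$. Each group meets at most one block, and the errors in Lemma~\ref{lem:merge} add up over the $O(L)$ levels of the tree. So each group gains $O(L^4)$ unmatched vertices, and $\nabla_{\omega_{ji}}y_j$ is $O(L^5\eps)$ times a $u_i$-tame demand. The approximation errors of size $n^{-7}$, on the blocks and on $X_j$, only add a negligible multiple of a balanced demand. Now (K3) gives \eqref{eq:g}.

\emph{The output.} In each part of the random partition, decompose $z_{J+1}$ in the same way, discard the matchings that disagree with $m_J$ on links touching $X_{J+1}$, and sample one of the others according to its weight. The samples agree on all edges between parts, so they form a matching $M$.

A vertex unmatched in $M$ is unmatched in $m_J$, which gives (iii). It is also within distance $\rho/2$ of $X_{J+1}$, which gives (ii). Finally, $u_{J+1}(e)=1$ with probability at least $1-\pi$, and in that case $e\in K$ is chosen with probability $(1\pm\pi)x(e)\pm n^{-7}$. This gives (i).\qed

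\section{The Coloring Procedure}\label{sec:color}

\subsection{The algorithm and its invariants}
Let $H$ be as in Proposition~\ref{prop:reduce}. To \emph{cut} an edge is to replace it by two half-edges and add it to a set $Y$, initially empty. Let $Z$ be the set of ordinary ends of edges in $Y$. We never cut two edges at the same ordinary vertex.

\begin{algo}\label{alg}
Start with $r=\Delta$ and $H_\Delta=H$. While $r\ge k_0$, perform the following \emph{batch}, where $t=\lfloor r/(10D)\rfloor$.
\begin{enumerate}
\item \emph{Refresh} (\S\ref{sub:refresh}) if this is the first batch, if $r$ is late, or if $r$ has halved since the last refresh.
\item Form disjoint sets $K_1,\dots,K_t$ of links. Each link independently joins $K_c$ with probability $p=D/r$ for each $c$.
\item Independently sample matchings $M_c\subseteq K_c$ using Proposition~\ref{prop:match}.
\item \emph{Repair} them (\S\ref{sub:repair}) into disjoint perfect matchings.
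\item Give each $M_c$ a new color and delete it. This produces $H_{r-t}$.
\end{enumerate}
\end{algo}

There are $O(D_1L)$ early batches and $O(D_0L)$ late ones. Let $\kappa(S)$ be the value of $|\partial S|/\Delta$ just after the first refresh. We show that w.h.p.\ the following hold in every batch.
\begin{enumerate}
\item[(Inv1)] After step (1), $|\partial S|/r\ge\min\{\kappa(S),10\}-O(\eta L)$ for every nonempty $S$.
\item[(Inv2)] Each terminal $w$ has at most $(d(w)/\Delta+0.001)r$ edges in $H_r$, of which at most $(\mu(x,w)/\Delta+0.001)r$ go to any one ordinary vertex $x$. Throughout the batch, each ordinary vertex has at most $r/L^5$ neighbors in $Z$.
\item[(Inv3)] If $r$ is early, then after step (1) each vertex has a family of at least $\delta r$ link-disjoint paths to the ground, with at most three links each. Each link is on $O(L^2r)$ of all these paths.
\end{enumerate}
In the analysis we halt the algorithm as soon as an invariant, or any other assertion made w.h.p., fails. By (Inv2), a terminal has at most $0.67r$ edges and at least $0.33r$ half-edges.

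\subsection{Refreshing}\label{sub:refresh}
Select each edge with two ordinary ends outside $Z$ with probability $L^2/r$. Find a maximal matching $N$ among the selected edges, and cut each edge of $N$ independently with probability $\sqrt\delta$.

W.h.p.\ every vertex is on at most $2L^2$ selected edges. Assign to each edge at a terminal a half-edge of that terminal, using each half-edge at most three times. Every ordinary $y\notin Z$ now gets an \emph{exit}. This is a half-edge at $y$, or an edge from $y$ to a terminal followed by its assigned half-edge, if either exists. If not, then w.h.p.\ $y$ is on a selected edge, so $y$ reaches an edge of $N$ via at most one other selected edge. This route is its exit, and it leads to the ground if the edge of $N$ is cut. Each link is on $O(L^2)$ exits. Below, a path that meets a cut edge simply ends there.

\emph{Early refreshes.} A terminal, or a vertex with fewer than $r/2$ ordinary neighbors, has $r/6$ disjoint paths to the ground with at most two links. Any other vertex $v$ has $\Omega(r/L^2)$ link-disjoint routes consisting of an edge $vy$ and the exit of $y$. So w.h.p.\ every vertex gets $\lceil\sqrt\delta\,r/L^3\rceil$ paths as in (Inv3).

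\begin{lemma}\label{lem:first}
W.h.p.\ $\kappa(S)\ge1+4\delta$ whenever $|S|\ge\Delta/100$.
\end{lemma}
\begin{proof}
If $|S|>\Delta/\delta$, the paths just constructed give $|\partial S|\ge|S|\sqrt\delta/L^6\ge2\Delta$. It remains to treat the sets with $|S|\le\Delta/\delta$ and $|\partial S|\le2\Delta$ in $H$. There are $n^{O(1)}$ of them, by (H2) and Lemma~\ref{lem:count} applied after joining each vertex to $\infty$ with capacity $\delta$. Such a set has at most six terminals, so it spans at least $\Delta|S|/3$ edges with ordinary ends. W.h.p.\ at least $L^2|S|/4$ of these edges and at most $4L^2$ edges of $\partial S$ are selected. Then $N$ has at least $|S|/20$ edges inside $S$. So w.h.p.\ $|\partial S|$ grows by at least $\sqrt\delta|S|/20\ge\delta|S|+4\delta\Delta$, and (H2) completes the proof.
\end{proof}

\subsection{Verifying (M1)--(M3)}\label{sub:verify}
By (H2), (H3), Lemma~\ref{lem:first} and (Inv1), we always have $|\partial S|\ge r/2$. They also give the rest of (M1), except when $r$ is late and $|S|>\Delta/100$.

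\emph{Late batches.} There are no groups, so step (3) already gives perfect matchings. Before the refresh, take a maximal family of disjoint connected sets of size $r_1^3$, and attach each remaining component to an adjacent set if there is one. This partitions the vertices into connected cells of moderate size. A cell that is a whole component has a half-edge, as $|\partial S|\ge r/2$. Any other cell has, within distance one, either a half-edge or $r_1^2$ vertices with exits. W.h.p.\ one of these exits leads to the ground.

So after the refresh every vertex has a path to the ground of moderate length, and each link is on at most $A$ of these paths, with $A$ moderate. As $r$ is moderate, this gives (M3). It also gives $|\partial S|\ge|S|/A$, which completes (M1).

For (M2), suppose a set $S\ni v$ has fewer than $r/4$ boundary links within distance $\rho$ of $v$. Let $S_i$ be the part of $S$ within distance $i<\rho$ of $v$. Since $|\partial S_i|\ge r/2$, at least half of $\partial S_i$ leads to $S_{i+1}\setminus S_i$. Thus $|S_{i+1}|\ge(1+1/(2Ar))|S_i|$, which forces $\rho=O(ArL)$. Menger's theorem now gives (M2).

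\emph{Early batches.} Here (M2) follows from (Inv3). To define the groups, split the edges with two ordinary ends into $O(L)$ bipartite graphs using the bits of the identifiers, and split these further using a network decomposition. By recursively removing sparse cuts, at least half the edges of any graph can be covered by vertex-disjoint subgraphs of conductance $\Omega(1/L)$. Do this $O(L)$ times in each cluster. The edges are then partitioned into bipartite graphs of conductance $\Omega(1/L)$, called \emph{hosts}, and each vertex is in at most $L^4/2$ of them.

An ordinary vertex $v$ with at least $r/2$ ordinary neighbors chooses a host in which its degree is at least $r/L^4$, and $s(v)$ records its side in that host. The vertices choosing a given host $Q$ form a group. Note that such a host has at least $r/L^4$ vertices. All other vertices are free.

Let $b$ be $u$-balanced. A free ordinary vertex spreads its demand equally over its half-edges and its edges to terminals. A terminal spreads the resulting demand, which is $O(u)$, over its half-edges. For a group with host $Q$, subtract a demand of size $O(L^4u/r)$ at each vertex of $Q$ to make the signed sum zero. What is left is at most $O(L^4u/r)\deg_Q(v)$ in absolute value at each $v$. By the conductance bound it is the divergence of a flow of size $O(L^5u/r)$ on $Q$. The subtracted demands total $O(L^8u/r)$ per vertex, and we spread them over the paths of (Inv3). This proves (M3) with $A=L^{O(1)}/\delta$.

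\subsection{Repairing}\label{sub:repair}
Let $r$ be early. A \emph{token} of color $c$ is a vertex unmatched in $M_c$. A link is \emph{available} at $v$ if it is in none of the current matchings and its other end, if any, is not in $Z$.

A token $v_0$ of color $c$ draws a \emph{trial} as follows. For $i=1,2,\dots$, choose a uniformly random available link $e_i$ at $v_{i-1}$; for $i=1$, choose only among the edges of the host of $v_0$.
\begin{itemize}
\item If $e_i$ is a half-edge, stop.
\item Otherwise, if $i\ge2$ and $v_{i-1}\notin Z$, stop and mark $e_i$ for cutting.
\item Otherwise let $y_i$ be the other end of $e_i$. Stop if $y_i$ is unmatched in $M_c$ or matched by a half-edge. If not, let $v_i$ be its partner in $M_c$.
\end{itemize}
All the $y_i$ lie outside $Z$, and for $i\ge1$ we have $v_i\in Z$ whenever $y_{i+1}$ is defined. So if the trial does not return to $v_0$, erasing loops turns it into an alternating path. To \emph{execute} the trial, cut the marked edge, if any, and switch $M_c$ along this path, using the half of the marked edge at $v_{i-1}$. This removes the token and creates no new ones.

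In each of $O(L)$ rounds, every token wakes up with probability $1/2$ and then draws a trial, independently of the others. We execute the trial unless one of the following happens:
\begin{itemize}
\item it has more than $c'L$ steps (for a large constant $c'$), returns to $v_0$, or ends at a token of its color that is awake;
\item one of its vertices $y_i,v_i$ ($i\ge1$) is such a vertex for another trial of its color;
\item it chooses the same link as another trial, or its marked edge shares an ordinary end with another marked edge.
\end{itemize}
A trial is abandoned once it exceeds $c'L$ steps.

\begin{lemma}\label{lem:repair}
W.h.p.\ all tokens are removed. In each round, given the past, the expected number of trials that choose a given link is at most $\pi L^{O(1)}t/r$, and the expected number that mark a given edge is at most $\pi L^{O(1)}/r$.
\end{lemma}
\begin{proof}
By (Inv2), the first step has at least $r/(2L^4)$ options, a later step from $Z$ has at least $0.98r$, and any other step has at least $0.3r$. Fix a color. A vertex $y$ is in at most $L^4$ hosts, and each host was chosen by at most $L^6$ tokens. So the expected number of trials with $y_1=y$ is at most $\tau=2L^{14}/r$.

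The map $y_i\mapsto v_i$ is injective, and every vertex has at most $0.67r$ edges to $Z$. By induction, the expected number of trials with $y_i=y$, or with $v_i=y$, is at most $0.7^{i-1}\tau$. Hence long trials are unlikely. Moreover, for one color, the expected number of trials choosing a given link is at most $L^5/r$, and the expected number marking a given edge is at most $L^{O(1)}/r^2$.

There are $t\le r/D_1$ colors. So, given one trial, the conflicts in the last two items have probability at most $L^{O(1)}/D_1$. A return to $v_0$ has probability $O(L/r)$. Thus each token is removed with probability at least $1/5$ per round.

Finally, by Proposition~\ref{prop:match}(ii) and a Chernoff bound, w.h.p.\ each vertex is exposed for at most $2\pi t$ colors after step (3). Trials of a color only visit vertices exposed for that color. This gives the stated expectations.
\end{proof}

\subsection{Maintaining the invariants}
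Call a link \emph{touched} in a batch if it lies in some $M_c$ after step (3) or is chosen by a trial. Let $F$ be a set of links fixed after step (1).

If $|F|\le20r$, then w.h.p.\ at most $|F|t/r+O(\eta t)$ of its links are touched. Indeed, w.h.p.\ $|F\cap K_c|\le40D$ for all $c$, and $\sum_c|F\cap K_c|\le|F|tp+\eta t$. Proposition~\ref{prop:match}(i) and Hoeffding's inequality then bound the contribution of step (3). By Lemma~\ref{lem:repair} and Chernoff bounds, the trials contribute at most $\pi L^{O(1)}t+L^{O(1)}\le\eta t$.

If $|F|>20r$, then at most half of $F$ is touched, except with probability $\exp(-\Omega(|F|/L^3))$. This follows from Lemma~\ref{lem:repair} and Chernoff bounds, since each link lies in $\bigcup K_c$ with probability at most $1/10$.

By Lemma~\ref{lem:count}, w.h.p.\ these bounds hold for all cuts $F=\partial S$ at once. Cutting edges never decreases $|\partial S|$. So $\min\{|\partial S|/r,10\}$ decreases by $O(\eta t/r)$ in a batch. Since $\sum t/r=O(L)$, we get (Inv1). Similarly, a family of $m\ge\delta r$ paths from (Inv3) loses at most $4mt/r$ paths in a batch. A constant fraction of it therefore survives until the next refresh, and (Inv3) follows.

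For (Inv2) we need the next lemma. Let $\zeta=\delta^{1/3}$, and let $Y$ and $Z$ now denote the final sets.

\begin{lemma}\label{lem:spread}
Let $F,F'$ be disjoint sets of edges of $H$ with $|F|+|F'|\le L^2$. The probability that the algorithm produces $H_r$, that $F\subseteq E(H_r)$, and that $F'\subseteq Y$ is at most
\[
\big((1+1/L)\,r/\Delta\big)^{|F|}\,(\zeta/\Delta)^{|F'|}.
\]
\end{lemma}
\begin{proof}
Consider one batch, with parameters $r$ and $t$, and condition on the past at each of its steps. Any $j$ given edges are all cut by the refresh with probability at most $(\sqrt\delta L^2/r)^j$. They are all cut by the repair with probability at most $(\pi L^{O(1)}/r)^j$, by Lemma~\ref{lem:repair} and since the trials of a round are independent and mark at most one edge each. There are $O(D_0L)$ refreshes and $O(D_1L)$ repairs, so the numerators in these bounds sum to at most $\zeta/2$ over the whole algorithm.

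Next consider $j\le L^2$ edges that are required to survive the batch. An edge of $K_c$ is colored if it is in $M_c$ after step (3) and its ends are not exposed. Given the sets $K_c$, this has probability at least $(1-3\eta)/D$, independently for different $c$. Assign the $j$ edges to the sets $K_c$ one at a time. Each of them joins a set containing none of the earlier ones with probability at least $(t-L^2)p$. So they all survive with probability at most
\[
\big(1-(1-4\eta)t/r\big)^j\le(1-t/r)^{(1-5\eta)j}.
\]
The product of the factors $(1-t/r)^{1-5\eta}$ over all batches before degree $r'$ is reached is at most $(1+1/L)r'/\Delta$. Now multiply these bounds, and sum over the steps in which the edges of $F'$ are cut.
\end{proof}

Let $F$ be a set of at most $\Delta$ edges, $m=(|F|/\Delta+0.001)r$, and $j=L^2$. Counting the $j$-subsets of $F\cap E(H_r)$ gives
\[
\P\big[|F\cap E(H_r)|\ge m\big]\le\Big(\frac{(1+1/L)|F|r/\Delta}{m-j}\Big)^j=n^{-\omega(1)}.
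\]
This proves the first part of (Inv2). Suppose an ordinary vertex $v$ has $m\ge r/L^5$ neighbors in $Z$. Then there are at least $(m/2)^L$ sequences of $L$ edge-disjoint two-edge paths from $v$, each with its first edge in $H_r$ and its second in $Y$. The expected number of such sequences is at most $(2\zeta r)^L$. Markov's inequality completes the proof of (Inv2).

\subsection{The remainder}
Let $k\in[k_0/2,k_0)$ be the final degree and put $q=k+1$. We have used $\Delta-k$ colors, so $q$ colors are left. The uncolored edges of $H$ form the multigraph $R=E(H_k)\cup Y$.

\begin{lemma}\label{lem:R}
W.h.p.\ $R$ has the following properties.
\begin{enumerate}
\item[(R1)] Ordinary vertices have degree at most $q$, and at most $q-1$ outside $Z$.
\item[(R2)] For every terminal $w$ and ordinary $x$, we have $d_R(w)\le(d(w)/\Delta+0.002)q$ and $d_R(w)+\mu_R(x,w)\le0.98q$.
\item[(R3)] No connected subgraph with at most $10L$ edges contains $2L$ vertices of $Z$.
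\item[(R4)] Any two ordinary vertices have fewer than $L$ common ordinary neighbors.
\end{enumerate}
\end{lemma}
\begin{proof}
(R1) holds by construction. The graph $H$ has at most $n\cdot O(\Delta)^m$ connected subgraphs with $m$ edges. By Lemma~\ref{lem:spread}, the expected number of connected subgraphs of $R$ with at most $12L$ edges, at least $L$ of them in $Y$, is at most $n\cdot O(k)^{12L}\zeta^L=n^{-\omega(1)}$. This gives (R3). It also shows that a terminal is on fewer than $L$ edges of $Y$, so (R2) follows from (Inv2) and (H1). Lastly, (R4) fails with probability at most $n^2(9k^2/\Delta)^L$.
\end{proof}

\section{Proof of Theorem \ref{theo:main}}\label{sec:end}

It remains to color $R$ with $q$ colors.

\subsection{Places where fans work}
We say that a fan \emph{succeeds} if it reaches the situation of Lemma~\ref{lem:fan}.

\begin{lemma}\label{lem:works}
In any proper partial $q$-edge-coloring of $R$, the fan at $x$ succeeds in each of these cases:
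\begin{enumerate}
\item[(a)] $x$ is ordinary, and every ordinary leaf misses a color;
\item[(b)] $x$ is ordinary, and some leaf is a terminal;
\item[(c)] $x$ and two of the leaves are terminals.
\end{enumerate}
\end{lemma}
\begin{proof}
Otherwise \eqref{eq:fan} holds. Let $x$ be ordinary. By (R2), a terminal leaf misses at least $0.02q$ more colors than it has fan edges. An ordinary leaf has one fan edge and misses a color unless it is in $Z$. By (R3), fewer than $2L$ leaves are in $Z$. This contradicts \eqref{eq:fan} in cases (a) and (b).

In case (c), the three terminals have disjoint missing sets. By (R2) and (H1) they are all pairs, and together they miss at least $0.99q$ colors. So there is no further terminal leaf, and there are at most $0.01q+2L$ ordinary leaves. Each leaf has at most four fan edges, so the fan has at most $0.05q$ edges. But \eqref{eq:fan} requires at least $0.66q$.
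\end{proof}

Call an interior vertex of a path \emph{good} if it is an ordinary vertex with no vertex of $Z$ in its closed neighborhood, or if it and its two neighbors on the path are terminals.

Among any $q^2$ consecutive interior vertices of a path in $R$, one is good. Otherwise, one of every three consecutive vertices is within distance one of $Z$. Each vertex of $Z$ accounts for at most $q+1$ of them. So we meet at least $2L$ vertices of $Z$, each within distance five of an earlier one, contrary to (R3).

\subsection{Multi-step Vizing chains}
The following lemma adapts the argument of \cite{Ber}.

\begin{lemma}\label{lem:chain}
Let $\phi$ be a proper partial $q$-edge-coloring of $R$, and let $x_0y_0$ be an uncolored edge whose fan at $x_0$ succeeds. Then $x_0y_0$ can be colored after recoloring edges within distance $\poly(q)$ of it.
\end{lemma}
\begin{proof}
A \emph{$\phi$-path} is a maximal two-colored path under $\phi$, possibly with no edges. Let $\Gamma(v)$ consist of the vertices within distance two of $v$, together with the neighbors of the ends of $\phi$-paths that meet $N[v]$. Then $|\Gamma(v)|\le Q=q^5$. Let $g=q^{20}$ and $\ell=(g+1)q^2$.

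In step $i$ we have an uncolored edge $x_iy_i$ and apply Lemma~\ref{lem:fan} at $x_i$. Unless this colors the edge, we shift to a leaf and obtain a $\gamma\sigma$-path starting there. If the path has at most $\ell$ edges, we swap it and finish. Otherwise let $P_i$ consist of its first $\ell$ edges. Choose $x_{i+1}$ uniformly among the first $g$ good vertices of $P_i$, and let $y_{i+1}$ be the next vertex. Uncolor $x_{i+1}y_{i+1}$, swap the part of the path before it, and use $\gamma$ on the uncolored fan edge.

Now $x_{i+1}$ misses one of the two colors of the path, say $\alpha$, and $y_{i+1}$ misses the other, $\beta$. The edge preceding $x_{i+1}$ has color $\beta$, so both path-neighbors of $x_{i+1}$ belong to its fan. By Lemma~\ref{lem:works}(a) or (c), this fan succeeds.

Call step $i\ge1$ \emph{safe} if $x_i\notin\Gamma(x_j)$ for all $j<i$, and $x_i\notin\Gamma(v)$ for all $v\in P_j$ with $j\le i-2$. We claim that as long as all steps are safe, the path in each step can be chosen to be a $\phi$-path. This is clear for step $0$.

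In a safe step $i$, the missing sets on $N[x_i]$ are the same as under $\phi$, apart from the extra colors $\alpha$ at $x_i$ and $\beta$ at $y_i$. Also, a $\phi$-path ending at a neighbor of $x_i$ avoids $N[x_j]$ for $j<i$, and avoids $P_j$ for $j\le i-2$. Let $\sigma$ be the color missed by two leaves; note that $\sigma\ne\alpha$.
\begin{itemize}
\item If $\sigma\ne\beta$, choose $\gamma$ missing at $x_i$ under $\phi$. Then $\{\gamma,\sigma\}$ is disjoint from $\{\alpha,\beta\}$, so the changes on $P_{i-1}$ do not affect the $\gamma\sigma$-paths.
\item If $\sigma=\beta$, take $\gamma=\alpha$ and the leaf $z'\ne y_i$ that misses $\beta$. Its $\alpha\beta$-path under $\phi$ avoids $N[x_{i-1}]$, so it is disjoint from the $\phi$-path containing $P_{i-1}$. Hence it is intact, avoids $x_i$ and $y_i$, and is not changed by the shift to $z'$.
\end{itemize}
This proves the claim. In particular, $x_i\in\Gamma(x_{i+1})$ as long as all steps up to $i$ are safe.

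Condition on the process up to the construction of $P_j$. Tracing the sequence $x_i,x_{i-1},\dots,x_{j+1}$ backwards, we get for every vertex $v$
\[
\P[x_i=v\text{ and all earlier steps are safe}]\le Q^{i-j-1}/g^{i-j}.
\]
So step $i$ is the first unsafe step with probability at most
\[
\sum_{a\ge1}(Q/g)^a+(\ell+1)\sum_{a\ge2}(Q/g)^a=O(q^{-7}).
\]
The process reaches step $L$ with all earlier steps safe with probability at most $n(Q/g)^L$. Hence, with positive probability, it finishes within $L$ steps, all of them safe.
\end{proof}

\subsection{Completing the proof}
For each $z\in Z$ with $q$ ordinary neighbors in $R$, choose an ordinary neighbor $x\notin Z$ that has no other neighbor in $Z$, and call the edge $xz$ \emph{special}. Such an $x$ exists: by (R3), fewer than $2L$ vertices of $Z$ are within distance two of $z$, and by (R4), each of them rules out at most $L$ candidates.

Color the edges of $R$ one at a time using Lemma~\ref{lem:chain}, in the following order.
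\begin{enumerate}
\item Edges between terminals. All leaves are terminals. Unless the fan succeeds at once, it acquires a second leaf, so Lemma~\ref{lem:works}(c) applies.
\item Non-special edges between ordinary vertices. Every ordinary vertex still misses a color, so Lemma~\ref{lem:works}(a) applies.
\item Special edges $xz$, with the fan at $x$. The only possible leaf in $Z$ is $z$, which misses a color, so Lemma~\ref{lem:works}(a) applies.
\item Edges from an ordinary vertex $x$ to a terminal, with the fan at $x$. Lemma~\ref{lem:works}(b) applies.
\end{enumerate}
Each of these four passes is a sequential procedure with radius $\poly(\log n)$, so it can be implemented efficiently.

Together with Algorithm~\ref{alg}, this colors the edges of $H$ with $(\Delta-k)+q=\Delta+1$ colors w.h.p. By Proposition~\ref{prop:reduce}, we obtain an efficient randomized algorithm for $(\Delta+1)$-edge-coloring $G$. Proper edge-colorings are locally checkable, so the derandomization theorem of \cite{GHK,RG} yields an efficient deterministic algorithm.\qed

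\end{document}
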